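# Exact Mixed State in a Smooth Multi-Well Potential: Complete Chaos on an Interval of Energies

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. Exact Mixed State — Formulation of the Problem
3. Chaoticity Criterion for a Smooth Well
4. A Parabolic Orbit That Survives a Change of Energy
5. Classical Dynamics in the Chaotic Well
6. Signatures of the Mixed State in Wave Function Structure
7. Conclusions

## 1. Introduction

A particle in a smooth planar potential,
$$H=\tfrac12|p|^2+V(q),\qquad q=(q_1,q_2),$$
is the simplest autonomous system in which local instability can produce random motion. If $V$ has several wells, the motion at one and the same energy may be regular in one well and chaotic in another. Berezovoj, Bolotin, Cherkaskiy and Ivashkevich [1] call this the *mixed state*. They observe it over a range of energies in several polynomial potentials and trace it in spectra and wave functions.

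Their evidence is numerical. A Poincaré section cannot exclude small islands in the chaotic well, nor prove that the chaotic trajectories have positive measure. The aim of the present work is to construct a potential in which the mixed state is exact throughout an interval of energies. The difficulty lies in the chaotic well.

Ergodicity over a range of energies is known for singular potentials, such as Knauf's Coulombic potentials on the torus [2]. Donnay and Liverani [3] found everywhere smooth potentials on the torus with ergodic motion, but these are adjusted to a chosen energy. Smoothing the walls of a dispersing billiard can create islands [4], and motion in a bounded smooth potential is not uniformly hyperbolic [5].

Bernoulli geodesic flows on the sphere were built by Donnay [6], by Burns and Gerber [7], and recently in positive curvature by Chen and Yang [8]. For a geodesic flow a change of energy only rescales time. For a potential it changes the shapes of the trajectories. The Hamiltonian example of coexistence in [9] is not constructed in the form "kinetic plus potential energy". We know of no earlier smooth potential, on the plane or on the flat two-torus, that is ergodic on an interval of energies.

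We proceed in four steps.

1. Ergodicity is reduced to the growth of a quadratic form, by the method of [7, 10, 11].
2. We construct a potential with a parabolic periodic orbit at every energy of an interval. This is the main new ingredient.
3. This orbit is made the boundary of a focusing cap, an idea taken from [3, 6, 7].
4. We derive the quantum consequences.

No numerical simulation is used.

## 2. Exact Mixed State — Formulation of the Problem

By a well at energy $E$ we mean a connected component of $\{V\le E\}$. All ergodic properties refer to the Liouville measure on $\Sigma_E=\{H=E\}$ and to physical time.

**Theorem 1.** *There are a potential $V_C\in C^\infty(\mathbb R^2)$, tending to $+\infty$ at infinity, and a number $E_0\in(0,\frac12)$ with the following property. For every $E\in[-E_0,E_0]$ the surface $\Sigma_E$ is nonempty, regular and compact. The flow on it has a positive Lyapunov exponent almost everywhere and is Bernoulli, hence ergodic and mixing. A smooth potential with the same property exists on a flat two-torus.*

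Replacing $V_C$ by $c_1V_C+c_2$ moves the interval to any prescribed compact interval.

A regular well is now easy to add. Put
$$V_R=v+\tfrac12\omega_1^2(q_1-d)^2+\tfrac12\omega_2^2q_2^2,\qquad v<-E_0,\quad \omega_{1,2}>0,$$
with $d$ so large that $\{V_C\le1\}$ and $\{V_R\le1\}$ are disjoint. A partition of unity gives a smooth $V$ that equals $V_C$ on the first set, equals $V_R$ on the second, exceeds $1$ elsewhere, and equals $|q|^2$ for large $|q|$.

**Corollary (exact mixed state).** *At every $E\in[-E_0,E_0]$ this potential has two wells. The motion is integrable in one and Bernoulli in the other.*

Let us explain the obstacle. A smooth focusing cap is bounded by a parabolic periodic orbit at a saddle-node bifurcation. When the energy changes, such an orbit normally disappears or splits into a hyperbolic and an elliptic orbit.

Circular symmetry cannot prevent this. A circular orbit of radius $r$ has energy $V+rV'/2$, and it is parabolic exactly when $r$ is a critical point of this function. By Sard's theorem this happens only for a null set of energies. Our orbit will therefore not be a circle, or even a convex curve.

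## 3. Chaoticity Criterion for a Smooth Well

### 3.1. Geometrical form of local instability

Put $\varepsilon=2E$. Where $V<E$, trajectories are geodesics of the Jacobi metric $(\varepsilon-2V)|dq|^2$. Let $K$ be its curvature, and let a dot denote the derivative in its arclength $\ell$. The normal deviation satisfies $\ddot J+KJ=0$. The pair $(J,\dot J)$ gives coordinates on $T\Sigma_E$ modulo the flow direction.

Take a positive function $\varphi(q)$ and put $j=J/\varphi$, $d\tau=d\ell/\varphi^2$. Then
$$j_{\tau\tau}+\mathcal Kj=0,\qquad \mathcal K=\varphi^3(K\varphi+\ddot\varphi).$$
Here $\mathcal K$ depends on position and direction. The form $Q=jj_\tau$ satisfies
$$Q_\tau=j_\tau^2-\mathcal Kj^2. \tag{1}$$
It therefore increases strictly on nonzero deviations wherever $\mathcal K<0$.

Suppose that $\varphi=1$ and $\nabla\varphi=\nabla V=0$ at some point. There $J=|p|\,\delta q_\perp$, $\dot J=\delta p_\perp/|p|$ and $p\cdot\delta p=0$, so
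$$Q=\delta q\cdot\delta p. \tag{2}$$

### 3.2. Reflection from a soft wall

**Lemma 1.** *Let $Z''=-W'(Z)$, where $W(0)=W'(0)=0$ and $\sqrt W$ is convex and strictly increasing for $Z\ge0$. Let a solution leave $Z=0$ with velocity $p>0$ and return. For every solution of the linearized equation, $\delta Z\,\delta Z'$ is at least as large at the return as at the departure.*

*Proof.* The inverse function $\zeta$ of $\sqrt{2W}$ is concave. Hence the return time
$$T(p)=2\int_0^{\pi/2}\zeta'(p\sin\vartheta)\,d\vartheta$$
is nonincreasing. Vary $p$ and the departure time $t_0$. The pair $(\delta Z,\delta Z')$ equals $(-p\,\delta t_0,\ \delta p)$ at departure and $(p\,\delta t_0+pT'\delta p,\ -\delta p)$ at return. The product increases by $-pT'(p)\,\delta p^2\ge0$. ∎

### 3.3. From local instability to ergodicity

The next criterion is a version of those of Burns and Gerber [7] and Katok and Burns [11]. We recall its proof because its last assertion is needed later. From Pesin's theory [12] we use the existence and absolute continuity of stable and unstable manifolds when the transversal exponents are nonzero.

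**Lemma 2.** *Let $\Sigma_E$ be compact and regular. Let $U\subset\Sigma_E$ be a connected open set, lying over $\{V<E\}$, on which $\mathcal K<0$. Suppose that almost every orbit meets $U$, and that $Q$ does not decrease between visits to $U$. Then the flow is ergodic and its transversal exponents are nonzero.*

*Moreover, every point of $U$ has a small cross-section that is crossed from side to side by the stable and unstable curves of almost all nearby points. The two families of curves are uniformly transversal.*

*Proof.* In $U$, equation (1) gives $Q_\tau\ge2\sqrt{-\mathcal K}\,Q$. Almost every orbit spends a positive fraction of its time in a compact part of $U$, so positive values of $Q$ grow exponentially. One exponent is thus positive. By conservation of volume the other is negative.

For small $c>0$ the form $\lambda=p\,dq-c\,d(p\cdot\nabla V)$ takes the positive value
$$|p|^2-cV''(p,p)+c|\nabla V|^2$$
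on the Hamiltonian field. After a smooth change of time the flow therefore preserves $\lambda$. Its unstable manifolds $W^u(z)$ are then curves tangent to $\ker\lambda$.

An unstable vector tends to zero in backward time. By recurrence and (1), it satisfies $Q(\xi)\ge c'|\xi|^2$, with $c'>0$ uniform on compact parts of $U$. For almost every $z$, almost all points of $W^u(z)$ are typical. By continuity the inequality holds for the tangent at every point of $W^u(z)\cap U$.

Both halves of $W^u(z)$ have infinite length for almost every $z$. Otherwise recurrence would give arbitrarily late images of one half with bounded length. But Fatou's lemma shows that the images of every subarc have length tending to infinity.

In a small flow box, $W^u(z)$ is a Lipschitz graph, and it cannot end inside the box. Its projection to the section therefore runs from side to side. The same holds for stable curves, on which $Q\le-c'|\xi|^2$.

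Thus the stable and unstable curves of almost all nearby points intersect. By Hopf's argument, time averages are locally constant almost everywhere in $U$. Since $U$ is connected and almost every orbit meets it, the flow is ergodic. Ergodicity is unaffected by the change of time. ∎

## 4. A Parabolic Orbit That Survives a Change of Energy

### 4.1. Perturbation theory to second order

Identify the plane with $\mathbb C$ and introduce coordinates $(u,\theta)$ by
$$q=z+\frac{1}{2\sqrt2\,z^2},\qquad z=e^{-u+i\theta},\qquad u\le0.11 .$$
The difference quotients of the second term are bounded by $e^{0.33}/\sqrt2<1$. The map is therefore conformal and injective, and its image is the exterior of a Jordan curve. The coordinate $u$ grows inwards, and $u=0$ is a nonconvex curve with threefold symmetry.

We have
$$|dq|^2=A\,(du^2+d\theta^2),\qquad A=e^{-2u}-b\,e^{u}+\tfrac12e^{4u},\qquad b=\sqrt2\cos3\theta .$$
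Writing $V=-\Phi/(2A)$, we obtain the Jacobi metric
$$G\,(du^2+d\theta^2),\qquad G=\Phi+\varepsilon A .$$

Let us call a closed geodesic *parabolic* if it carries a positive periodic solution $\varphi$ of $\ddot\varphi+K\varphi=0$.

Suppose that $\Phi=1-\tilde a(\theta)u^3/3+O(u^4)$. Suppose also that $u=\varepsilon u_1(\theta)+\varepsilon^2u_2(\theta)+O(\varepsilon^3)$ is a smooth family of closed geodesics. The geodesic equation $2Gu''=(1+u'^2)(G_u-u'G_\theta)$ gives
$$2u_1''=A_u,\qquad 2u_2''=-\tilde a u_1^2+A_{uu}u_1-AA_u-A_\theta u_1' . \tag{3}$$
The coefficients are taken at $u=0$, where
$$A=\tfrac32-b,\qquad A_u=-b,\qquad A_{uu}=12-b,\qquad A_{uu}+A_{\theta\theta}=12+8b .$$

Along the family, $K=\varepsilon(\tilde au_1-6-4b)+O(\varepsilon^2)$. If the geodesics are parabolic, with $\varphi\to1$ as $\varepsilon\to0$, then $\oint K\varphi\,d\ell=0$ gives
$$\langle\tilde au_1\rangle=6. \tag{4}$$
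Brackets denote the mean over $\theta$.

Let us solve (3) and (4) with a constant $\tilde a=a$. The first equation gives $u_1=m+b/18$, and (4) gives $am=6$. Since $\langle b^2\rangle=1$ and $\langle b'^2\rangle=9$, a periodic $u_2$ exists exactly when
$$a\Big(m^2+\frac1{324}\Big)=\Big(12m-\frac1{18}\Big)-1+\frac12 .$$
This is the equation $324m^2-30m-1=0$. We take
$$m=\frac{5+\sqrt{61}}{108},\qquad a=18(\sqrt{61}-5)>0,$$
and fix a corresponding $u_2$. Since $m>\sqrt2/18$, the function $u_1$ is strictly positive.

### 4.2. The exact family

**Lemma 3.** *Near $u=0$ there is a smooth function $\Phi=1-au^3/3+O(u^4)$ such that, for every small $\varepsilon$, the metric with $G=\Phi+\varepsilon A$ has a parabolic closed geodesic $\gamma_\varepsilon$. The geodesic and its periodic solution $\varphi_\varepsilon$ depend smoothly on $\varepsilon$, with $\gamma_0=\{u=0\}$ and $\varphi_0=1$.*

*Proof.* We prescribe the orbits and solve for the potential, as in Szebehely's inverse problem [13]. The energy of each orbit is left unknown. It will be chosen to make that orbit parabolic.

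Since $u_1>0$, the curves $u=su_1+s^2u_2$ foliate a neighborhood of $u=0$. Label their orthogonal trajectories by $\vartheta$, equal to $\theta$ at $s=0$. Then
$$du^2+d\theta^2=N^2ds^2+L^2d\vartheta^2,$$
with $N=u_1$, $L=1$ and $L_s=0$ at $s=0$. The curve with label $s$ is a geodesic at $\varepsilon=\varepsilon(s)$ exactly when
$$\partial_s(L^2\Phi)+\varepsilon(s)\,\partial_s(L^2A)=0. \tag{5}$$

Assume (5). The normal velocity of the family in the Jacobi metric is $n=N\sqrt G$. Differentiating the geodesic condition in $s$ gives
$$\ddot n+Kn=\varepsilon'(s)\,\partial_\nu\frac{A}{2G}=\varepsilon'(s)\,\frac{\partial_s(L^2A)}{2NL^2G^{3/2}},$$
where $\partial_\nu$ is the unit normal derivative at fixed $\varepsilon$. Consequently $\varphi=nX$ solves $\ddot\varphi+K\varphi=0$ exactly when
$$\partial_\vartheta\Big(\frac{N^2\sqrt G}{L}\,\partial_\vartheta X\Big)+\lambda\,\frac{\partial_s(L^2A)}{2L\sqrt G}\,X=0,\qquad \lambda=\varepsilon'(s). \tag{6}$$

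Regard $\lambda$, $s$, $\varepsilon$ and $\Phi(s,\cdot)\in C^1(S^1)$ as independent data. Let $\mu$ be the largest periodic eigenvalue of the operator in (6). It is simple, has a positive eigenfunction, and depends smoothly on the data.

At $s=\varepsilon=0$ and $\Phi=1$ the operator is $X\mapsto(u_1^2X')'+\lambda u_1u_1''X$. For $\lambda=1$ it annihilates the positive function $1/u_1$. Thus $\mu=0$ there, and
$$\frac{\partial\mu}{\partial\lambda}=\frac{\langle u_1''/u_1\rangle}{\langle u_1^{-2}\rangle}=\frac{\langle(u_1'/u_1)^2\rangle}{\langle u_1^{-2}\rangle}>0 . \tag{7}$$
The implicit function theorem solves $\mu=0$ in the form $\lambda=\Lambda(s,\varepsilon,\Phi(s,\cdot))$, with $\Lambda$ smooth.

Equation (5) and the equation $\varepsilon'=\Lambda$ form a smooth ordinary differential equation in the Banach space $C^1(S^1)\times\mathbb R$. Solve it with $\Phi=1$ and $\varepsilon=0$ at $s=0$. The function $\varepsilon(s)$ is smooth and $\varepsilon'(0)=1$. Integration of (5) shows that $\Phi$ is smooth in both variables. The positive solutions of (6), normalized by $\langle X\rangle=\langle1/u_1\rangle$, give $\varphi_\varepsilon$.

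It remains to find the Taylor expansion of $\Phi$. On $u=0$, equation (5) gives $\Phi_u=0$. The equation for $n$ reads $u_1''+Ku_1=A_u/2$, so $K=0$ and $\Phi_{uu}=0$ there. Hence $\Phi=1-\tilde a(\theta)u^3/3+O(u^4)$ for some $\tilde a$.

Write $s=\varepsilon+c_0\varepsilon^2+O(\varepsilon^3)$. The second equation of (3) holds for the pair $(a,u_2)$ by definition. It also holds for $(\tilde a,\ u_2+c_0u_1)$, because our curves are geodesics. Subtraction gives
$$2c_0\,u_1''/u_1=(a-\tilde a)u_1 .$$
By (4) the right side has mean zero. By (7) this forces $c_0=0$, and therefore $\tilde a\equiv a$. ∎

## 5. Classical Dynamics in the Chaotic Well

### 5.1. The potential

The well will be a square box with soft walls and a central hill.

**The hill.** Put
$$F(u)=1-\frac{au^3}{3}-10^4u^4$$
for $0\le u\le0.11$ and for small negative $u$. Near zero, $(\log F)''=-2au+O(u^2)$. We can therefore continue $F$ smoothly to all $u<0$ so that $(\log F)''>0$ and $-1<(\log F)'<0$ there.

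Note that $F'<0$ for $u\ne0$, and that $F<0$ for $u\ge0.1$. Also $\sqrt{1-F}$ is convex for $u\ge0$. Indeed, for $W=c_3u^3+c_4u^4$ with $c_3,c_4>0$,
$$2WW''-W'^2=3c_3^2u^4+12c_3c_4u^5+8c_4^2u^6\ge0 .$$

For $0\le u\le0.11$ set $V_0=-F/(2A)$. Extend $V_0$ smoothly, with positive values, to the interior of the curve $u=0.11$.

**The dispersing region.** On $u<0$ the function $w_1=\log(F/A)$ is strictly subharmonic, because $\log A$ is harmonic. It tends to $-\infty$ at infinity.

Let $\rho$ be the smooth function with $\rho(t)=0$ for $t\le0$ and $\rho''(t)=e^{-1/t}$ for $t>0$. Put
$$w_2=w_\infty+c\,\rho\big(\log(R/|q|)\big).$$
Choose the constants in the following order:

- $w_\infty$ so that $w_1>w_\infty+2$ for $-1\le u\le0$;
- $R$ so large that $u<-1$ and $w_1<w_\infty-1$ for $|q|\ge R/2$;
- $c>0$ so that $w_2\le w_\infty+1$ for $u\le0$, where $|q|>1/2$.

Let $M$ be smooth and convex, with $M(t)=0$ for $t\le-1$ and $M(t)=t$ for $t\ge1$. The function $w=w_2+M(w_1-w_2)$ equals $w_1$ for $-1\le u\le0$ and equals $w_2$ for $|q|\ge R/2$. For $u<0$ and $|q|<R$,
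$$\Delta w=M'\Delta w_1+(1-M')\Delta w_2+M''|\nabla(w_1-w_2)|^2>0 .$$
Set $V_0=-e^w/2$ for $u\le0$. Then $V_0$ is smooth on the plane, and it is a negative constant for $|q|\ge R$.

For a small $u_0>0$, fixed in Section 5.2, define the annulus
$$\mathcal D=\{u<-u_0,\ |q|<R\}.$$
Since $\rho'\le t\rho''$, the ratio $|\nabla w|^2/\Delta w$ is bounded on $\mathcal D$. The identity
$$\Delta\log(e^w+\varepsilon)=\frac{e^w\big[(e^w+\varepsilon)\Delta w+\varepsilon|\nabla w|^2\big]}{(e^w+\varepsilon)^2}$$
then shows that $K<0$ on all of $\mathcal D$ for small $|\varepsilon|$.

**The parabolic orbits.** Let $\chi$ be a smooth cutoff, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. For small $\delta<u_0$, replace $F$ in the strip $|u|\le\delta$ by
$$\Phi_\delta=F+\chi(u/\delta)(\Phi-F),$$
with $\Phi$ from Lemma 3. Call the resulting potential $V_\delta$. Since $\Phi-F=O(u^4)$,
$$\|\Phi_\delta-F\|_{C^3}=O(\delta). \tag{8}$$
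For fixed $\delta$ and small $|\varepsilon|$, the curves $\gamma_\varepsilon$ are parabolic orbits of $V_\delta$.

**The walls.** Finally, put
$$V=V_\delta+\rho(|q_1|-2R)^2+\rho(|q_2|-2R)^2. \tag{9}$$
For small $|E|$ the region $\{V\le E\}$ is a compact annulus, and $\nabla V\neq0$ on its boundary. We call its part $u\ge-u_0$ the *cap*.

### 5.2. Normal form near the parabolic orbit

Let $(x,y)$ be Fermi coordinates of $\gamma_\varepsilon$, with $y>0$ towards the hill. For small $u_0$, $\delta$ and $\varepsilon$ they cover $|u|\le2u_0$. The metric is
$$dy^2+B^2dx^2,\qquad B_{yy}=-KB,\quad B(x,0)=1,\quad B_y(x,0)=0 .$$

Define $Q$ by means of the function
$$\varphi=1+\chi(u/2u_0)\,(\varphi_\varepsilon(x)-1).$$
For fixed $\delta$ it tends smoothly to $1$ as $\varepsilon\to0$. Hence $\mathcal K<0$ over $\mathcal D$ for small $|\varepsilon|$.

In the strip $|u|\le u_0$ put $Y=y/\varphi$, $P=Y_\tau=\varphi\dot y-\dot\varphi y$ and $K_0(x)=K(x,0)$. The geodesic equations, together with $\varphi_\varepsilon''=-K_0\varphi_\varepsilon$, give
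$$\ddot y=\frac{B_y}{B}(1-\dot y^2)=-K_0y(1-\dot y^2)+O(y^2),\qquad \ddot\varphi=-K_0\varphi(1-\dot y^2)+O(y).$$
Thus $Y_{\tau\tau}=\varphi^2(\varphi\ddot y-\ddot\varphi y)$ is divisible by $y^2$, and $\mathcal K-\varphi^2K_0P^2$ is divisible by $y$. We obtain the exact equations
$$Y_{\tau\tau}=-\alpha Y^2,\qquad \mathcal K=\beta Y+\kappa P^2,\qquad \kappa=\varphi^2K_0 . \tag{10}$$
The coefficients are smooth functions of position, direction and $\varepsilon$.

At $\varepsilon=0$ they are
$$\kappa=0,\qquad \beta=\frac Ky,\qquad \alpha=\frac{1-P^2}{By^2}\int_0^yKB\,dy .$$
By (8), the curvature and the Fermi coordinates converge in $C^1$, as $\delta\to0$, to those of the *model* $G=F(u)$. So if first $\varepsilon\to0$ and then $\delta\to0$, we have uniformly
$$\kappa\to0,\qquad \beta\to a+O(u),\qquad \alpha\to(1-P^2)\big(\tfrac a2+O(u)\big). \tag{11}$$

Now fix $u_0$ with $8(1+a)u_0^3<\frac14$. Take it so small that, for small $\delta$ and then small $\varepsilon$, throughout the strip
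$$|Y|\le2u_0,\qquad \beta>\frac a2,\qquad \frac a4<\alpha<a\ \text{ if }|P|\le\frac12 . \tag{12}$$

### 5.3. Passage through the cap

Burns and Gerber [7] showed that focusing caps tolerate suitably constrained perturbations. In the version below, the only constraint is that the boundary orbit stays parabolic.

**Lemma 4.** *For every sufficiently small $\delta$ there is $\varepsilon_0>0$ such that, for $|\varepsilon|\le\varepsilon_0$:*

*(a) the only orbits that stay in the cap for all time are the two orientations of $\gamma_\varepsilon$;*

*(b) on every passage through the cap, $Q$ at the exit is at least $Q$ at the entrance, for every deviation.*

*Proof.* After the change of time $dt=A\,dt'$, the motion in the cap is the zero-energy motion of
$$\tfrac12(p_u^2+p_\theta^2-G).$$
This description remains regular where $G=0$.

Suppose the lemma fails. Take counterexamples with $\delta_n\to0$, and with $\varepsilon_n$ so small that $G_n\to F$ in $C^3$ and (11) holds along the sequence. On bounded time intervals, the flows and their derivatives converge to those of the model.

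(a) In the model, $d^2u/dt'^2=F'(u)/2\le0$, with equality only at $u=0$. A bounded concave function on $\mathbb R$ is constant. So the only complete model orbits in the cap have $u\equiv0$.

By compactness, $|Y|+|P|$ is then uniformly small on the complete orbits of the $n$-th system in the cap. By (10) and (12), $Y$ is concave and bounded on such an orbit. It is therefore constant, and (10) gives $Y\equiv0$.

(b) Consider a passage that violates the claim. By (1), it either reaches $Y=0$ or contains a point with $Y<0$ and $\mathcal K>0$. In both cases (10) and (12) give a point $z_n$ of the passage with
$$|Y|\le\eta_nP^2,\qquad \eta_n=\tfrac2a\sup|\kappa|\to0 .$$
Here $p_n=|P(z_n)|$ is positive, since otherwise the orbit would be $\gamma_\varepsilon$. We may assume that $z_n$ converges and that $p_n\to p$.

*Transversal passages, $p>0$.* The limiting model orbit crosses $u=0$ transversally twice. It enters and leaves the cap transversally.

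On its two parts in $u<0$ the curvature is negative, so $Q$ increases strictly. At $u=0$ we have $F=1$ and $F'=0$. As in (2), this gives
$$Q=\delta u\,\delta p_u+\delta\theta\,\delta p_\theta .$$
Between the two crossings, the first term does not decrease, by Lemma 1. The second does not decrease either, since the motion in $\theta$ is free.

The total increment of $Q$ is therefore a positive definite quadratic form. This is an open condition, so it holds for large $n$, a contradiction.

*Grazing passages, $p=0$.* Put $Y=p_n^{2/3}Z$ and $\tau=p_n^{-1/3}\sigma$, with $\sigma=0$ at $z_n$. Then
$$Z''=-\alpha Z^2,\qquad j''=-(\beta Z+\kappa p_n^{4/3}Z'^2)\,j,\qquad Q=p_n^{1/3}jj' ,$$
with $Z(0)\to0$ and $Z'(0)=\pm1$. By (11), a subsequence converges to a solution of
$$Z''=-\tfrac a2Z^2,\qquad j''=-aZj,\qquad Z'^2+\tfrac a3Z^3=1 .$$

Consider the finite interval between the two moments at which the limiting solution has $Z=-1$. Where $Z<0$, the product $jj'$ increases strictly. Across $Z\ge0$ it does not decrease, by Lemma 1 with $W=aZ^3/6$. Hence, for large $n$, the increment of $Q$ over this interval is positive definite.

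At the end of the interval, for large $n$,
$$Y<0,\qquad P<0,\qquad P^2<(1+a)|Y|^3 .$$
These inequalities persist until the orbit leaves the cap. Indeed, they imply $|P|<\frac12$. Then $P$ decreases, and
$$\frac{dP^2}{d|Y|}=2\alpha Y^2<3(1+a)Y^2 .$$
On this final part of the passage,
$$\mathcal K\le-\tfrac a2|Y|+|\kappa|(1+a)|Y|^3<0 .$$
Time reversal gives the same conclusion on the initial part. So $Q$ increases over the whole passage, again a contradiction. ∎

### 5.4. Ergodicity

Fix $\delta$ as in Lemma 4, and let $|E|$ be small. Let $U$ be the part of $\Sigma_E$ over $\mathcal D$. It is open and connected, and $\mathcal K<0$ on it. Passages through the cap do not decrease $Q$.

Outside the disc $|q|<R$ the variables $q_1$ and $q_2$ separate. An excursion from the disc begins and ends at points where (2) applies:
$$Q=\delta q_1\delta p_1+\delta q_2\delta p_2 .$$
Each term is nondecreasing in free flight and, by Lemma 1, across each reflection of its own coordinate. This covers orbits that enter a corner. Hence $Q$ does not decrease between visits to $U$.

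An orbit that avoids $U$ is either $\gamma_\varepsilon$ or an orbit of the separable system. In that system, a coordinate with free momentum $p_i>0$ has period $8R/p_i+2T(p_i)$. This is strictly decreasing in $p_i$. Since $p_1^2+p_2^2$ is fixed, the ratio of the two periods is strictly monotone in $p_1$.

On all but countably many invariant tori the orbits are therefore dense, and so they enter the disc. The remaining tori and the sets $p_i=0$ have measure zero.

Lemma 2 now shows that the flow is ergodic, with nonzero transversal exponents, at every small $|E|$.

### 5.5. Mixing in physical time

By Pesin's theorem [12] (see also [11, §3]), an ergodic smooth volume-preserving flow with nonzero transversal exponents is Bernoulli unless it has a nonconstant eigenfunction. We exclude eigenfunctions at all energies simultaneously, using the usual comparison of periods.

**Lemma 5.** *Suppose that the flow $S^t$ has a measurable eigenfunction, $\Psi\circ S^t=e^{i\omega t}\Psi$ with $|\Psi|=1$. Then $e^{i\omega T}=1$ for the period $T$ of every periodic orbit that meets $U$.*

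*Proof.* Let $o\in U$ lie on the orbit. Let $\mathcal P$ be the return map along the orbit to the section of Lemma 2. The fixed point $o$ is hyperbolic, because $Q$ increases strictly.

On an invariant set of full measure, $\Psi$ takes equal values at any two points that are asymptotic in forward or in backward time. Indeed, two such typical orbits lie simultaneously, at arbitrarily late times, in a compact set of measure greater than $1/2$ on which $\Psi$ is continuous.

Along a stable or unstable curve in the section, the time shift needed to make two orbits asymptotic varies continuously. On the typical points of such a curve, $\Psi$ therefore agrees with a continuous function.

Choose a typical unstable curve $\Gamma^u$ crossing the local stable curve of $o$. By the inclination lemma, arcs of $\mathcal P^k\Gamma^u$ converge to the local unstable curve of $o$. By Lemma 2 and absolute continuity, some typical stable curve meets these arcs, for all large $k$, at typical points $z_k=\mathcal P^kx_k$ with $x_k\in\Gamma^u$.

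Both $x_k$ and $z_k$ converge. Hence so do $\Psi(x_k)$ and $\Psi(z_k)$.

The distance from $\mathcal P^ix_k$ to $o$ is exponentially small in $\min(i,k-i)$. The flight time from $x_k$ to $z_k$ is therefore $kT+\mathrm{const}+o(1)$. So $e^{i\omega kT}$ converges, which requires $e^{i\omega T}=1$. ∎

A smooth hyperbolic invariant measure yields horseshoes, by Katok's theorem and its version for flows [14]. Thus at $E=0$ there are infinitely many hyperbolic periodic orbits. They all meet $U$, because $\gamma_0$ and the periodic orbits of the separable system have multiplier $1$.

Choose three of them, no two related by time reversal, with periods $T_1,T_2,T_3$. Their traces in $\mathcal D$ are distinct geodesics, so their crossings are isolated.

For $i=1,2$ choose a small disc, compactly contained in $\mathcal D$, that meets the three traces only in one arc of the $i$-th. Let $f_i\ge0$ be a smooth bump in this disc. Require that it be positive somewhere on the arc and have zero normal derivative along it. Replace $V$ by
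$$(1+t_1f_1+t_2f_2)V .$$
For small $t=(t_1,t_2)$ the inequality $\mathcal K<0$ over $\mathcal D$ persists. So all the preceding conclusions persist as well.

At $E=0$ the three curves remain trajectories. The formula $T_i=\oint|dq|/\sqrt{-2V}$ shows that $\partial T_i/\partial t_k$ is negative for $i=k$ and zero otherwise. Hyperbolic orbits continue smoothly in $(t,E)$. Therefore
$$(t_1,t_2,E)\mapsto(T_1/T_3,\ T_2/T_3,\ E)$$
is a diffeomorphism of a small box $|t|\le t_0$, $|E|\le E_0$ onto its image.

The preimage of $\mathbb Q^2\times\mathbb R$ is a countable union of smooth curves. Its projection to the $t$-plane has measure zero. Choose $t$ outside this projection. Then the three periods are not commensurable for any $|E|\le E_0$, and Lemma 5 forces $\omega=0$. The flow is Bernoulli at each of these energies. This potential is $V_C$.

For the torus $\mathbb R^2/(4R\mathbb Z)^2$, omit the walls in (9). The motion outside the disc is then free, and every orbit of irrational slope enters the disc. The rest of the proof is unchanged. This proves Theorem 1. ∎

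## 6. Signatures of the Mixed State in Wave Function Structure

Three numerical observations of [1] can now be proved for the potential of the Corollary:

- most states live in a single well;
- the regular states are close to oscillator states;
- two quasi-crossings of different regular levels do not occur together.

The equidistribution argument below is that of Helffer, Martinez and Robert [15]. Theorem 1 supplies its hypothesis on a fixed energy window. A splitting into regular and chaotic states was proved for mushroom billiards by Gomes [16].

Let $\hat H=-\hbar^2\Delta/2+V$ and $I=[-E_0,E_0]$. Let $\mathcal V_R$ and $\mathcal V_C$ be the phase volumes of $H^{-1}(I)$ over the two wells. The parameters $(v,\omega_1,\omega_2)$ range over a compact box, with $d$ fixed.

**Theorem 2.** *For almost every $(v,\omega_1,\omega_2)$ there is $c>0$ with the following property. For all small $\hbar$, the members $\psi_k$ of any orthonormal eigenbasis with $E_k\in I$ split into three classes.*

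1. *There are $(2\pi\hbar)^{-2}(\mathcal V_R+o(1))$ regular states. Each is within $e^{-c/\hbar}$ in norm of a single oscillator eigenstate of $V_R$.*
2. *There are $(2\pi\hbar)^{-2}(\mathcal V_C+o(1))$ chaotic states. Each has norm at most $e^{-c/\hbar}$ in the regular well. For $f\in C_c^\infty(\mathbb R^4)$ with mean $\bar f(E)$ over the chaotic component of $\Sigma_E$,*
$$\hbar^2\sum_{\rm chaotic}\big|\langle \mathrm{Op}_\hbar(f)\psi_k,\psi_k\rangle-\bar f(E_k)\big|^2\to0 .$$
3. *The energies of the remaining states lie in one interval of length $e^{-c/\hbar}$. There are $O(\hbar^{-1})$ of them.*

*Proof.* Let $\hat H_C$ and $\hat H_R$ be the one-well operators. The levels of the second are
$$\lambda_n=v+\hbar\omega_1(n_1+\tfrac12)+\hbar\omega_2(n_2+\tfrac12).$$
Call $n$ *resonant* if $\lambda_n\le3/4$ and $\lambda_n$ is within $\hbar^{10}$ of $\operatorname{spec}\hat H_C$.

*Double resonances.* Let $h=2^{-l}$ and $\hbar\in[h/2,h]$. By the min–max principle, the levels below $1$ are Lipschitz in $\hbar$ with constant $O(h^{-1})$. Each operator has $O(h^{-2})$ such levels.

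Cover $[h/2,h]$ by a grid of step $h^{11}$, which has $O(h^{-10})$ points. Suppose that $n\ne n'$ are both resonant. Then at the nearest grid point, $\lambda_n$ and $\lambda_{n'}$ lie in a parameter-independent set of length $O(h^8)$.

If $n_i\ne n_i'$, the map $(v,\omega_i)\mapsto(\lambda_n,\lambda_{n'})$ has Jacobian of modulus at least $h/2$. The corresponding parameters thus have measure $O(h^{15})$. Summing over the grid and over $O(h^{-4})$ pairs gives $O(h)$. By the Borel–Cantelli lemma, for almost all parameters and all small $\hbar$, at most one $n$ is resonant.

*Localization.* For $X=C,R$ take a cutoff $\chi_X$, supported in $\{V_X<1\}$ and equal to $1$ on $\{V_X\le3/4\}$. Agmon's estimate [17] gives, with $\eta=e^{-c_1/\hbar}$ for some $c_1>0$,
$$\|(1-\chi_C-\chi_R)\psi_k\|\le\eta^2,\qquad \|(\hat H_X-E_k)\chi_X\psi_k\|\le\eta^2 .$$
Hence $\|\chi_X\psi_k\|\le\eta$ whenever $E_k$ is farther than $\eta$ from $\operatorname{spec}\hat H_X$.

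Call $\psi_k$ chaotic if this distance condition holds for $X=R$. Call it regular if the condition holds only for $X=C$. The remaining energies are within $\eta$ of the unique resonant level. The Weyl law with remainder $O(\hbar^{-1})$ [17] bounds their number.

For almost all frequencies, $|r\cdot\omega|\ge c_2|r|^{-2}$ for all $r\in\mathbb Z^2\setminus\{0\}$. The oscillator levels below $1$ are then at least $c_3\hbar^3$ apart. So each regular state is exponentially close to one oscillator state. The local Weyl law, applied to $\chi_R$ and $\chi_C$, gives the two counts.

*Equidistribution.* Put $g=\chi_C\,(f-\bar f(H))$, where $\bar f$ is extended smoothly from $I$ with compact support. Let $g_T$ be the average of $g$ along the flow over time $T$. Egorov's theorem and the local Weyl law give
$$\limsup_{\hbar\to0}\ (2\pi\hbar)^2\sum_{E_k\in I}|\langle\mathrm{Op}_\hbar(g)\psi_k,\psi_k\rangle|^2\le\int_{H^{-1}(I)}|g_T|^2\,dq\,dp .$$
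On $H^{-1}(I)$ the function $g$ vanishes over the regular well and has mean zero on each chaotic level. By Theorem 1 the right side tends to zero as $T\to\infty$.

For a chaotic state, the matrix element of $g$ equals $\langle\mathrm{Op}_\hbar(f)\psi_k,\psi_k\rangle-\bar f(E_k)+O(\hbar)$. The theorem follows, with any $c<c_1$. ∎

## 7. Conclusions

The mixed state can be exact over a whole interval of energies. One well of a smooth planar potential is integrable, while the other is Bernoulli and has no stability islands at any energy of the interval. For almost all parameters of the regular well, all but a vanishing fraction of the quantum states divide into oscillator states and equidistributed states.

The construction rests on a nonconvex periodic orbit that stays parabolic as the energy varies. Once the shapes of the orbits are prescribed, parabolicity becomes an eigenvalue problem for the rate at which the energy changes from one orbit to the next.

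Several problems remain open. Our potential is smooth but not analytic, and its chaotic well contains a hill. We have not estimated the length of the energy interval relative to the depth of the well. The results do not decide the nature of the chaotic component in the polynomial potentials of [1]. It would be interesting to know whether ergodicity on an interval is possible in an analytic potential or in a simply connected well.
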